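\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title{Second-Order Deconfinement in Ising Lattice QCD\\ from Polymers and Lee--Yang Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the thermal deconfinement transition of Ising lattice gauge theory in $3+1$ and more dimensions is of second order when the coefficient of the spatial plaquettes is small. This holds for every number of time slices. The Polyakov loop is continuous, there is no latent heat, the string tension tends to zero, and the critical correlations obey power-law bounds. Heavy fluctuating Ising quarks turn the transition into an analytic crossover. The main tool is a Lee--Yang theorem for ferromagnets with weak many-body interactions of infinite range. Its proof is in the appendix.
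\end{abstract}

\section{Introduction}

Krey \cite{Krey} discusses quantum chromodynamics by means of an ``Ising Lattice QCD'', which is Wegner's gauge theory \cite{Wegner} coupled to Ising quarks. He argues from analogies with spin glasses and polymers that the plasma is reached through a second-order transition of the 3d Ising class. Here we determine the order of the transition of this model rigorously, in an open region of couplings. Three lines of earlier work bear on the question.

(i) If the spatial plaquettes are dropped, the gauge theory becomes a nearest-neighbour spin model \cite{Polyakov,Susskind}. Svetitsky and Yaffe \cite{SY} argued that the full theory is in the universality class of that model, \emph{provided} its transition is continuous. Heavy quarks are expected to act as a magnetic field \cite{BU}. The existence of thermal deconfinement was proved by Borgs and Seiler \cite{BS}, see also \cite{TY}, but their methods do not give its order. In three space-time dimensions one can use duality with the Ising model, see e.g.\ \cite{DS}. In four the dual is again a gauge theory.

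(ii) For the 3d Ising model itself, continuity of the magnetization was proved only after Krey's paper, by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}. The translation-invariant Gibbs states were classified by Bodineau \cite{Bodineau} and Raoufi \cite{Raoufi}. These results need pair interactions, whereas the spatial plaquettes generate many-body interactions of unbounded range. Weak finite-range perturbations have been controlled at criticality in the plane \cite{GGM,OAI}, where the unperturbed model is solvable.

(iii) The Lee--Yang theorem \cite{LY} extends to certain many-body interactions at low temperature \cite{BBCK,LR}. Ruelle \cite{Ruelle} characterized the Lee--Yang polynomials in a fixed number of variables and showed that they form a set with non-empty interior.

We make Ruelle's stability uniform in the volume and in the range of the perturbation. We then show that this stability by itself excludes a first-order transition. To our knowledge this gives the first proof of a continuous thermal deconfinement transition in a $(3+1)$-dimensional gauge theory that does not reduce to a spin model with pair interactions.

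\section{Ising lattice QCD at finite temperature}

Space is the torus $(\Z/L\Z)^d$, with $d\ge3$ and $L\ge4$ even. Euclidean time is a circle of $N\ge2$ links. (For $N=1$ the Polyakov loops form exactly an Ising model.) There is a quark $s_i=\pm1$ on each site and a gluon $U_{ik}=\pm1$ on each link. Let $U_p$ be the product of the gluons around a plaquette $p$. The Polyakov loop $P_x$ is the product of the $N$ temporal gluons over the spatial site $x$. The Boltzmann weight is
\begin{equation}\label{model}
\exp\Big(\beta\sum_{p\ \rm temporal}U_p+b\sum_{p\ \rm spatial}U_p
+\kappa\sum_{\rm links}s_iU_{ik}s_k+h\sum_xP_x\Big),
\end{equation}
and the pressure is $p(\beta,b,\kappa,h)=\lim L^{-d}\log Z$. In Hamiltonian language, $(\tanh\beta)^N$ is the Boltzmann factor of one link of electric flux, and $Nb$ is the magnetic coupling divided by the temperature. Large $\beta$ thus means high temperature.

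For static quarks, $\kappa=0$, the order parameter, the correlation function and the string tension at $h=0$ are
\[
m=\partial_h^+p,\qquad G(x)=\lim_{L\to\infty}\langle P_0P_x\rangle,\qquad
\sigma=-\lim_{n\to\infty}\frac{\log G(ne_1)}{Nn}.
\]
The existence of these limits is part of the proof. We write $|x|$ for the maximum norm and $\Lambda_n=\{|x|\le n\}$.

\begin{theorem}\label{main}
For every $d\ge3$ there are positive constants $\eps,c_1,c_2,n_0$, depending only on $d$, such that the following holds for all $N\ge2$, $\beta>0$ and $0\le b<\eps/N$. In {\rm(a)--(c)}, $\kappa=0$.
\begin{itemize}
\item[\rm(a)] The order parameter $m$ is continuous in $(\beta,b)$. There is $\beta_c=\beta_c(N,b)\in(0,\infty)$ such that $m=0$ for $\beta\le\beta_c$ and $m>0$ for $\beta>\beta_c$.
\item[\rm(b)] There is no latent heat: $p(\beta,b,0,0)$ is continuously differentiable in $(\beta,b)$.
\item[\rm(c)] At $\beta=\beta_c$,
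\[
c_1n^{-d}\le\sum_{n\le|x|\le2n}G(x)\le c_2n^2\qquad(n\ge n_0).
\]
The string tension is positive for small $\beta$, vanishes at $\beta_c$, and tends to zero as $\beta\uparrow\beta_c$.
\item[\rm(d)] For $0<\kappa<\eps/N$ the pressure $p(\beta,b,\kappa,0)$ is real analytic in $(\beta,b,\kappa)$, at every $\beta>0$.
\end{itemize}
\end{theorem}

At $\kappa=0$ and $b,h\ge0$, the weight \eqref{model} is a many-body ferromagnet in the gluons. Griffiths' inequalities \cite{KS} therefore apply: products of gluons have non-negative expectations and non-negative covariances.

\section{Relation to the ferromagnet}

The proof has three steps.
\begin{itemize}
\item A polymer expansion turns the Polyakov loops into an Ising ferromagnet with a weak many-body perturbation.
\item Every such ferromagnet has the Lee--Yang property. Since the property survives further small perturbations, there are at most two pure phases, related by the spin flip.
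\item An infrared bound excludes a jump of the order parameter.
\end{itemize}

On a graph with spins $P_x=\pm1$, an \emph{interaction} $\Phi$ assigns to every finite, non-empty, \emph{connected} vertex set $A$ a complex function $\Phi_A$ of the spins in $A$. It is \emph{symmetric} if every $\Phi_A$ is real and even under $P\to-P$. Given $J_0>0$, put
\begin{equation}\label{norm}
C=\frac5{1-e^{-2J_0}},\qquad D=2C,\qquad K=D^2,\qquad
\|\Phi\|=\sup_x\sum_{A\ni x}K^{|A|}\|\Phi_A\|_\infty .
\end{equation}
Note that $K\ge100$. Sums over $xy$ run over the edges of the graph.

\begin{theorem}\label{LY}
Consider any finite graph and any $J\ge J_0$. Let $\Phi$ be symmetric and $\Psi$ arbitrary, with $\|\Phi\|,\|\Psi\|\le1/24$. If $\re h_x>\|\Psi\|$ for all $x$, then
\begin{equation}\label{Zgen}
\sum_P\exp\Big(J\sum_{xy}P_xP_y+\sum_A(\Phi_A+\Psi_A)+\sum_xh_xP_x\Big)\ne0 .
\end{equation}
\end{theorem}

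No sign condition is imposed on $\Phi$. The proof is in the appendix. We shall need one correlation inequality that follows from it.

\begin{corollary}\label{union}
In Theorem~\ref{LY} let $\Psi=0$, and let $\langle\cdot\rangle$ be the expectation at zero field. For every vertex set $B$ and $x\notin B$,
\[
\langle P_x\mid P_B=+\rangle\le\sum_{y\in B}\langle P_xP_y\rangle .
\]
\end{corollary}

\begin{proof}
Substitute $t_v=\tanh h_v$. By Theorem~\ref{LY} and Hurwitz's theorem, $\langle\prod_v(1+t_vP_v)\rangle\ne0$ if each $t_v$ is zero or has positive real part. Hence
\[
f(t)=\frac{\langle P_x\prod_{y\in B}(1+tP_y)\rangle}{\langle\prod_{y\in B}(1+tP_y)\rangle}
\]
is holomorphic for $\re t>0$, and $1+uf(t)\ne0$ whenever $\re u>0$. Thus $\re f\ge0$ in the right half-plane. The Poisson representation of $\re f$ shows that $f(t)/t$ is non-increasing for real $t>0$. Since $f(0)=0$, we get $f(1)\le f'(0)$, which is the claim.
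\end{proof}

\section{Gauge invariance and polymers}

Put $\theta=\tanh\kappa$, and define $J$ and $h_\kappa$ by
\[
\tanh J=(\tanh\beta)^N,\qquad\tanh h_\kappa=\theta^N .
\]

\begin{lemma}\label{eff}
Given $d$ and $J_0$, there is $\eps>0$ with the following property. For $N\ge2$, $\beta>0$, $|b|<\eps/N$ and $0\le\kappa<\eps/N$, the sum of \eqref{model} over all configurations with given Polyakov loops is
\begin{equation}\label{effective}
\gamma^{L^d}\exp\Big(J\sum_{xy}P_xP_y+(h+h_\kappa)\sum_xP_x+\sum_A\Phi^L_A\Big).
\end{equation}
Here $\gamma>0$ is analytic in $(\beta,\kappa)$, the interaction $\Phi^L$ is real, and:
\begin{itemize}
\item[\rm(i)] $\Phi^L$ is holomorphic in $(\beta,b,\kappa)$, with $\|\Phi^L\|\le1/100$, on a complex neighbourhood of the given point that does not depend on $L$.
\item[\rm(ii)] At the given point, the part of $\Phi^L$ that is odd under $P\to-P$ has norm at most $h_\kappa/100$.
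\item[\rm(iii)] There is a translation-invariant interaction $\Phi$ on $\Z^d$, with the same properties, such that $\Phi^L_A=\Phi_A$ for $|A|<L$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to a constant, the sum over the quarks is $\sum_\Gamma\theta^{|\Gamma|}U(\Gamma)$. Here $\Gamma$ runs over the link sets with even degree at every site, and $U(\Gamma)$ is the product of the gluons in $\Gamma$.

By gauge invariance we may set all temporal gluons equal to $1$, except in the last layer, where they equal $P_x$. The $N$ gluons $u_t$ over a spatial edge $xy$ then form an Ising ring, with weight
\[
\exp\Big(\beta\sum_{t<N}u_tu_{t+1}+\beta P_xP_y\,u_Nu_1\Big).
\]
Its sum is $2^N(\cosh^N\beta+P_xP_y\sinh^N\beta)$, a constant times $e^{JP_xP_y}$. Let $E_P$ be the expectation for the product of the normalized ring weights.

For each square $q$ of the spatial torus put $f_q=\exp(b\sum_{p\text{ over }q}U_p)-1$, and expand $\prod_q(1+f_q)$. In a term of the expansion, call a square occupied if it carries $f_q$. Call a spatial edge occupied if $\Gamma$ has a link over it. A \emph{polymer} $X$ is a non-empty set of squares and edges, connected through common vertices. Its vertex set $V(X)$ is connected and has at most $4|X|$ elements.

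Over a vertex outside the occupied cells, $\Gamma$ is empty or is the whole time circle. This gives the factor $1+\theta^NP_x$, a constant times $e^{h_\kappa P_x}$. We extract this factor at every vertex. Since the rings are independent, what remains is the partition function of vertex-disjoint polymers with activities
\[
w(X,P)=\prod_{x\in V(X)}(1+\theta^NP_x)^{-1}\sum_\Gamma\theta^{|\Gamma|}
E_P\Big[U(\Gamma)\prod_{q\in X}f_q\Big].
\]
Now $\Gamma$ lies over $V(X)$, and its spatial links project exactly onto the edges in $X$.

Take $\eps\le1/4$. Choose the complex neighbourhood so that $N|b|,N|\theta|\le2\eps$ and each normalized ring weight has total variation at most $2$. Let $\delta=e^{2\eps}-1$. A square contributes $|f_q|\le\delta$. The sum over the links of $\Gamma$ above an edge contributes $(1+|\theta|)^N-1\le\delta$. Given the spatial links, there are at most two choices of $\Gamma$ over each vertex. Finally $|1+\theta^NP_x|^{-1}\le2$, and at most $4|X|$ rings are involved. Hence
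\begin{equation}\label{act}
|w(X,P)|\le(2^{12}\delta)^{|X|}.
\end{equation}
The factors $\theta$ of the temporal links have not been used in this bound.

Now let the parameters be real. The flip $P\to-P$ does not change $E_P$ or $f_q$. It changes $U(\Gamma)$ only if $\Gamma$ has an odd number of links in the last temporal layer. Since all degrees are even, this parity is the same in all $N$ layers. Such a $\Gamma$ therefore carries an unused factor at most $\theta^N$. The prefactor of $w$ changes by at most $2|V(X)|\theta^N2^{|V(X)|}$. Together these give
\begin{equation}\label{odd}
|w(X,P)-w(X,-P)|\le\theta^N(2^{16}\delta)^{|X|}.
\end{equation}

Let $\Phi^L_A$ be the sum of those terms of the Mayer series of the logarithm whose polymers cover exactly the vertex set $A$. Only connected $A$ occur. Let $\bar\Phi_A$ be the corresponding sum of absolute values, with all activities replaced by $(2^{17}\delta)^{|X|}$. At most $c(d)^n$ polymers of size $n$ contain a given vertex. The weight $K^{|A|}$ is absorbed by multiplying each activity by $K^{4|X|}$. The convergence theorem for the cluster expansion \cite[Ch.~5]{FV} thus gives
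\[
\sum_{A\ni x}K^{|A|}\bar\Phi_A\le1/100
\]
if $\eps$ is small in terms of $d$ and $K$. This proves (i).

For (ii) we may assume $\theta>0$, since otherwise $w$ is even. By \eqref{act} and \eqref{odd}, the activities $w(X,P)+z[w(X,-P)-w(X,P)]$ are bounded by $(2^{17}\delta)^{|X|}$ for $|z|\le\theta^{-N}$. Schwarz's lemma in $z$ gives $|\Phi^L_A(-P)-\Phi^L_A(P)|\le2\theta^N\bar\Phi_A$. Since $\theta^N\le h_\kappa$, (ii) follows.

For (iii), use the same series on $\Z^d$. A connected set of fewer than $L$ sites does not wrap around the torus.
\end{proof}

The terms with $|A|\ge L$ contribute at most $K^{-L}$ per site. So $p-\log\gamma$ is the pressure of the corresponding spin model on $\Z^d$. Likewise, every limit point of the torus laws of $P$ is a translation-invariant Gibbs state of that model.

We now fix $J_0=J_0(d)$ small, and then $\eps$ small. For $J\le J_0$ and $h$ near $0$, the whole interaction in \eqref{effective} then lies in the domain of the ordinary high-temperature expansion \cite{Israel,FV}. There the Gibbs state is unique, correlations decay exponentially, and the pressure is analytic in all parameters. In particular $m=0$ and $\sigma>0$ when $\kappa=0$. For $J\ge J_0$ we have Theorem~\ref{LY}.

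\section{Consequences for phase coexistence}

\begin{theorem}\label{states}
On $\Z^d$ consider the nearest-neighbour coupling $J\ge J_0$ together with a symmetric, translation-invariant interaction with $\|\Phi\|\le1/48$. Let $m$ be the right derivative of the pressure with respect to the field, at zero field. Then every translation-invariant Gibbs state at zero field is a mixture of one ergodic state $\mu^+$, with $\mu^+(P_0)=m$, and its spin flip $\mu^-$.
\end{theorem}

\begin{proof}
We use two standard facts on absolutely summable interactions \cite[Chs.~14--16]{Georgii}. First, the translation-invariant Gibbs states form a compact convex set $\mathcal G$ whose extreme points are ergodic. Second, the one-sided derivative of the pressure along a perturbation with density $f$ is $\max_{\mu\in\mathcal G}\mu(f)$.

Let $f\ne0$ be a real local function. Add to the exponent $h\sum P_x$ and $s$ times the sum of the translates of $f$, and call the pressure $p_f(h,s)$. Then
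\begin{equation}\label{support}
\varphi_f(h,s):=\lim_{t\downarrow0}\frac{p_f(th,ts)-p_f(0,0)}t
=\max_{\mu\in\mathcal G}\big[h\mu(P_0)+s\mu(f)\big].
\end{equation}
We attach $f$ to a cube containing its support. Its translates then form an interaction of finite norm $k_f$. For small $t>0$ and any box $\Lambda$, Theorem~\ref{LY} shows that the partition function $Z_\Lambda(th,ts)$ with free boundary conditions has no zeros in either of these cases:
\begin{itemize}
\item[(A)] $h=1$, and $s$ is complex with $|s|<1/k_f$. Here the new term is $\Psi$.
\item[(B)] $f$ is even, $s=1$ and $\re h>0$. Here the new term is added to $\Phi$.
\end{itemize}
In both cases $[Z_\Lambda(th,ts)/Z_\Lambda(0,0)]^{1/(t|\Lambda|)}$ is holomorphic in the free variable. Its modulus is at most $\exp(|h|+|s|\|f\|_\infty)$. We let $\Lambda\uparrow\Z^d$ and then $t\downarrow0$, and apply Vitali's theorem each time. It follows that $e^{\varphi_f}$ extends holomorphically to the domains (A) and (B), with the same bound.

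By (A), $\varphi_f(1,s)$ is differentiable at $s=0$, where its value is $m$. By \eqref{support}, each $\mu\in\mathcal G$ with $\mu(P_0)=m$ gives a supporting line $m+s\mu(f)$ of this function. Hence $\mu(f)=\partial_s\varphi_f(1,0)$. As $f$ is arbitrary, there is exactly one such state. We call it $\mu^+$.

Now let $\mu\in\mathcal G$ be ergodic. After a spin flip we may assume $m_0:=\mu(P_0)\ge0$. It remains to show that $m_0=m$. Let $M_\ell$ be the average of the spins in $\Lambda_\ell$, and choose the even function
\[
f_\ell=-\max\{|M_\ell|-m_0,\,0\},\qquad\|f_\ell\|_\infty\le1 .
\]
For $0<h\le1$ we have $hM_\ell+f_\ell\le hm_0$ pointwise, so $\varphi_{f_\ell}(h,1)\le hm_0$. On the other hand, $\mu(f_\ell)\to0$ by the ergodic theorem. Therefore
\[
\lim_{\ell\to\infty}\varphi_{f_\ell}(h,1)=m_0h\qquad(0<h\le1).
\]
The domain (B) and the bound $e^{|h|+1}$ do not depend on $\ell$. By Vitali's theorem the same limit therefore holds for \emph{all} $h>0$. Inserting $\mu^+$ in \eqref{support} gives $\varphi_{f_\ell}(h,1)\ge mh-1$. Thus $m_0h\ge mh-1$ for all $h>0$, and so $m_0=m$.
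\end{proof}

For $\Phi=0$ this is the nearest-neighbour case of \cite{Bodineau,Raoufi}. The use of small perturbations to deduce uniqueness from the absence of zeros, as in (A), goes back to \cite{Ruelle72}.

We return to the gauge theory at $\kappa=h=0$. Then $\Phi$ is symmetric, by Lemma~\ref{eff}(ii). Theorem~\ref{states}, or uniqueness if $J\le J_0$, shows that $\mathcal G$ has exactly one flip-invariant element,
\[
\bar\mu=\tfrac12(\mu^++\mu^-).
\]
This has three consequences. The torus laws of $P$ converge to $\bar\mu$, so $G$ exists. By ergodicity of $\mu^\pm$,
\begin{equation}\label{lro}
\lim_{\ell\to\infty}\bar\mu(M_\ell^2)=m^2 .
\end{equation}
Finally, $\bar\mu$ \emph{is weakly continuous in} $(\beta,b)$. Indeed, the interaction is continuous in norm, so every limit point of $\bar\mu$ along converging parameters is a flip-invariant element of $\mathcal G$ at the limit.

\section{Reflections and an infrared bound}

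Infrared bounds for Polyakov loops are due to Borgs and Seiler \cite{BS}. For the Ising gauge group, Gaussian domination \cite{FSS,FILS} gives the following form. Put $E(k)=2\sum_{j=1}^d(1-\cos k_j)$.

\begin{lemma}\label{IR}
For $\kappa=h=0$ and $b\ge0$, the Fourier transform of $\langle P_0P_x\rangle$ on the torus is at most $1/(JE(k))$ for $k\ne0$.
\end{lemma}

\begin{proof}
For a real function $g$ on the spatial torus, let $Z(g)$ be the partition function with the additional factor
\[
\exp\Big(-\frac J2\sum_{xy}\big[(P_x+g_x-P_y-g_y)^2-(P_x-P_y)^2\big]\Big).
\]
Cut the torus into two halves by a pair of planes that bisect spatial edges, and denote the reflection by a prime. We gauge the gluons that cross the planes to $1$. A crossing spatial plaquette then contributes $\cosh b+UU'\sinh b$, a kernel of positive type.

For a crossing edge $xx'$, let $v_t$ be the product of the temporal gluons over $x$ and $x'$ in layer $t$. Up to a constant this edge contributes
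\[
e^{\beta\sum_tv_t-J\prod_tv_t}\;e^{-\frac J2(P_x+g_x-P_{x'}-g_{x'})^2}.
\]
The Gaussian factor is of positive type. With $a=\tanh\beta$, the first factor is a positive multiple of
\[
\Big(1-a^N\prod_tv_t\Big)\prod_t(1+av_t)
=\sum_{S\subset\{1,\dots,N\}}\big(a^{|S|}-a^{2N-|S|}\big)\prod_{t\in S}v_t .
\]
All coefficients are non-negative, so this factor is of positive type too.

The Cauchy--Schwarz inequality now gives $Z(g)^2\le Z(g^+)Z(g^-)$, where $g^\pm$ are the reflection-symmetric extensions of the two halves of $g$. The maximum of $Z(g)$ is attained, and if $g$ is a maximizer, so are $g^\pm$. Choose a maximizer with the fewest edges on which $g_x\ne g_y$. It has none, since reflection across such an edge would lower their number for $g^+$ or for $g^-$. Hence $Z(g)\le Z(0)$. The second order in $g$ is the stated bound.
\end{proof}

Let $L\to\infty$. Away from $k=0$, the spectral measure of $G$ has a density at most $1/(JE(k))$ with respect to $dk/(2\pi)^d$. Its atom at $0$ is $m^2$, by \eqref{lro}. The lattice Green function decays like $|x|^{2-d}$, so with $c=c(d)$,
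\begin{equation}\label{unif}
0\le\bar\mu(M_\ell^2)-m^2\le\frac cJ\,\ell^{\,2-d},\qquad 1=G(0)\le m^2+\frac cJ .
\end{equation}

\section{The plasma transition}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(a)}]
For each $\ell$, $\bar\mu(M_\ell^2)$ is continuous in $(\beta,b)$. By \eqref{unif} these functions converge locally uniformly to $m^2$, so $m$ is continuous. By Griffiths' inequalities and \eqref{lro}, $m$ is non-decreasing in $\beta$. It vanishes for $J\le J_0$, and by \eqref{unif} it is positive for $J>c$. We can therefore put $\beta_c=\max\{\beta:m=0\}$. Note that $J\ge J_0$ at $\beta_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(b)}]
By Lemma~\ref{eff}, the interaction is continuously differentiable in norm as a function of $(\beta,b)$. Its partial derivatives are symmetric. The pressure is Lipschitz in the interaction. The one-sided partial derivatives of $p-\log\gamma$ are therefore the maximum and the minimum over $\mathcal G$ of the expectation of an even continuous function. All states in $\mathcal G$ agree with $\bar\mu$ on even functions, so the partial derivatives exist. They are continuous because $\bar\mu$ is.
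\end{proof}

\section{The string tension}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(c)}]
Since $G\ge0$, the sum of $G$ over $\Lambda_{2n}$ is at most a constant times $n^d\bar\mu(M_{2n}^2)$. The upper bound thus follows from \eqref{unif}, because $m=0$ and $J\ge J_0$ at $\beta_c$.

For the lower bound we use a finite-size criterion. Let $\beta\ge\beta_c$, and put
\[
B=\{n\le|y|\le2n\},\qquad S_n=\sum_{y\in B}G(y),\qquad a_n=\bar\mu(P_0\mid P_B=+).
\]
Griffiths' inequalities and Corollary~\ref{union} hold on the torus and pass to the limit. They give $0\le a_n\le S_n$.

Condition on all spins outside $\Lambda_{n-1}$, with $P_B=+$. The spins outside $\Lambda_{2n}$ enter the conditional law only through terms $\Phi_A$ with $A$ meeting $\Lambda_{n-1}$ and $|A|>n$. The sup norms of these terms add up to at most $(2n)^dK^{-n}$. So for $n\ge n_0(d)$, the conditional expectation of $P_0$ is always within $2^{-n}$ of its average $a_n$.

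For $|x|\ge5n$, we apply this first around $0$ and then around $x$. Conditioning on plus spins is a limit of ferromagnetic fields, so Griffiths' inequalities give
\begin{equation}\label{square}
G(x)\le\bar\mu\big(P_0P_x\mid P_{B\cup(B+x)}=+\big)
\le a_n(a_n+2^{-n})+2^{-n}\le S_n^2+2^{1-n}.
\end{equation}
Hence $S_{5n}\le(21n)^d(S_n^2+2^{1-n})$. Put $r_n=(105n)^dS_n$. After enlarging $n_0$ we obtain
\[
r_{5n}\le r_n^2+\tfrac14\qquad(n\ge n_0).
\]
Suppose that $r_n\le1/2$ for one $n\ge n_0$. Then $r_{5^jn}\le1/2$ for all $j$. By \eqref{square}, $G$ tends to zero at infinity, and so $m=0$. Consequently $r_n>1/2$ for all $n\ge n_0$ and all $\beta>\beta_c$. By continuity $r_n\ge1/2$ at $\beta_c$, which is the lower bound.

Griffiths' inequalities give $G(x+y)\ge G(x)G(y)$, and $G>0$ by comparison with $b=0$. So $\sigma$ exists and equals $\inf_n[-(Nn)^{-1}\log G(ne_1)]$. In particular it is upper semicontinuous in $\beta$. Taking $y=(x_1,-x_2,\dots,-x_d)$ gives $G(x)^2\le G(2x_1e_1)$. By lattice symmetry, $G(x)\le e^{-N\sigma|x|}$. The lower bound on $S_n$ now forces $\sigma=0$ at $\beta_c$, and upper semicontinuity gives $\sigma\to0$ as $\beta\uparrow\beta_c$. Positivity for $J\le J_0$ was noted after Lemma~\ref{eff}.
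\end{proof}

\section{Fluctuating quarks}

Quarks generate the field $h_\kappa$, and also infinitely many odd many-body terms. Lemma~\ref{eff}(ii) says that the field dominates these terms, however small it is.

\begin{proof}[Proof of Theorem~\ref{main}{\rm(d)}]
Fix a real point $(\beta,b,\kappa)$ with $\kappa>0$. We may assume $J\ge J_0$. In Theorem~\ref{LY}, take for $\Phi$ the even part of $\Phi^L$ at this point. For nearby complex parameters, collect in $\Psi$ the odd part at the real point, the change of $\Phi^L$, and the change of the pair coupling.

By Lemma~\ref{eff} and Cauchy's estimate, there is a polydisc, independent of $L$, on which $\|\Psi\|\le h_\kappa/50\le1/24$ and the field has real part greater than $h_\kappa/2$. So $Z$ has no zeros there. The functions $Z^{1/L^d}$ are holomorphic and uniformly bounded on the polydisc, and they converge to $e^p$ at its real points. By Vitali's theorem, $p$ is analytic.
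\end{proof}

\section{Conclusion}

For $Nb<\eps$, Ising lattice QCD with static quarks has a second-order deconfinement transition. This establishes in that region the continuity which the Svetitsky--Yaffe argument assumes. The constant $\eps$ does not depend on the number of time slices. The picture in \cite{Krey} needs one correction: with heavy fluctuating quarks, the model has no transition at all in this region.

Theorems~\ref{LY} and~\ref{states} do not refer to gauge theory. They show that a sufficiently weak symmetric perturbation with exponential decay cannot give the Ising ferromagnet a latent heat, in any dimension.

We have not proved that the critical exponents equal those of the 3d Ising model, nor that $\sigma>0$ on the whole interval $\beta<\beta_c$. Non-abelian gauge groups and the transition on the isotropic line $b=\beta$ are not covered. Some restriction on the couplings is to be expected, since the isotropic theory in four dimensions has a first-order bulk transition according to simulations \cite{CJR}.

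\section*{Appendix: the Lee--Yang argument}

We use two facts from Ruelle \cite[Prop.~2(e) and Thm.~3]{Ruelle}. Let $Q(z)=\sum_{X\subset V}q_X\prod_{x\in X}z_x$ have no zeros in the open unit polydisc, and put $Q^\dagger(z)=\sum_X\bar q_{V\setminus X}\prod_{x\in X}z_x$. Then:
\begin{itemize}
\item[(R1)] $|q_X|\le|q_\emptyset|$ for all $X$.
\item[(R2)] $Q+z'Q^\dagger$, with one more variable $z'$, has no zeros in the open unit polydisc.
\end{itemize}
If $q_\emptyset\ne0$, it suffices to check the hypothesis at points where all $z_x\ne0$. This follows from Hurwitz's theorem, applied to one variable at a time.

As in other inductive proofs of the absence of zeros, see \cite{Barvinok}, we carry along a bound on ratios of partition functions. The point here is that a spin fixed to $+1$ exerts the field $J$ on its neighbours. A connected set can therefore be fixed spin by spin, at a bounded cost per spin.

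\begin{proof}[Proof of Theorem~\ref{LY}]
Choose a vertex $a(A)$ in each $A$, and put
\[
\eta_A=D^{|A|}\|\Psi_A\|_\infty,\qquad W_A=\Phi_A+\Psi_A+\eta_AP_{a(A)} .
\]
The fields added at any one vertex sum to at most $\|\Psi\|$. It is therefore enough to prove \eqref{Zgen} with $W$ in place of $\Phi+\Psi$, for all $\re h_x>0$. All fields below have positive real parts. By \eqref{norm},
\begin{equation}\label{small}
\sum_{A\ni x}D^{|A|}\|e^{W_A}-1\|_\infty\le2\sum_{A\ni x}D^{|A|}\|W_A\|_\infty
\le2(\|\Phi\|+2\|\Psi\|)\le\tfrac14 .
\end{equation}

For a vertex set $V$, let $Z_V$ be the partition function of the spins in $V$, with the edges and the terms $W_A$ contained in $V$. Let $Z_V[F]$ be the same sum with a function or an indicator $F$ inserted. Call $B\subset V$ \emph{anchored} if each of its connected components contains a vertex with $\re h_x\ge J_0$. Unions of anchored sets are anchored. We prove by induction on $|V|$, for all admissible $\Phi$, $\Psi$ and fields at once:
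\begin{itemize}
\item[(I)] $Z_V\ne0$.
\item[(II)] $|Z_V[P_B=+]|\le C^{|B|}|Z_V|$ for every anchored $B$.
\end{itemize}
Both statements are trivial for $V=\emptyset$.

We have $Z_V=e^{\sum h_x}Q(z)$, with $z_x=e^{-2h_x}$ and $q_\emptyset\ne0$. So whenever (I) is known for a given $V$ and $W$, (R1) yields
\begin{align}
|Z_V[P_B=\tau]|&\le|Z_V[P_B=+]|\qquad(B\subset V,\ \tau\in\{\pm1\}^B),\label{dom}\\
|Z_V|&\ge(1-e^{-2\re h_y})\,|Z_V[P_y=+]|\qquad(y\in V).\label{one}
\end{align}
For \eqref{dom}, multiply the $z_x$ with $x\in B$ by new variables and apply (R1) in those variables. For \eqref{one}, apply (R1) in $z_y$ alone.

Assume now that (I) and (II) hold for all proper subsets of $V$.

\medskip\noindent\emph{Step 1: fixing one spin.}
Let $y\in V$ and $V'=V\setminus\{y\}$. Let $h'$ be the field $h$ increased by $J$ at the neighbours of $y$. For a function $F$ of the spins in $V'$,
\[
Z_V[F\,\mathbf 1_{P_y=+}]=e^{h_y}\,Z_{V'}\Big[F\prod_{y\in A\subset V}e^{W_A}\Big],
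\]
where the right side is taken at $P_y=+1$ and with the field $h'$. Each set $A\setminus\{y\}$ is anchored for $h'$, because $A$ is connected.

Let $F$ be the indicator of $P_{B'}=+$, with $B'\subset V'$ anchored for $h'$. Expand the product as a sum, over families $\mathcal A$, of $\prod_{A\in\mathcal A}(e^{W_A}-1)$. Each term, multiplied by $F$, depends on the spins of an anchored set of size at most $|B'|+\sum_{\mathcal A}|A|$. It is non-zero on at most $2^{\sum_{\mathcal A}|A|}$ of their configurations. By \eqref{dom} and (II) for $V'$, it contributes at most
\[
C^{|B'|}\,|Z_{V'}|\prod_{A\in\mathcal A}D^{|A|}\|e^{W_A}-1\|_\infty .
\]
By \eqref{small}, the products for non-empty $\mathcal A$ sum to at most $e^{1/4}-1<1/3$. Taking $B'=\emptyset$ gives
\[
|Z_V[P_y=+]|\ge\tfrac23\,|e^{h_y}Z_{V'}|>0 .
\]
For general $B'$ we get the upper bound $\frac43C^{|B'|}|e^{h_y}Z_{V'}|$. Therefore, if $y\in B\subset V$ and $B\setminus\{y\}$ is anchored for $h'$,
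\begin{equation}\label{pin}
|Z_V[P_B=+]|\le2C^{|B|-1}\,|Z_V[P_y=+]| .
\end{equation}

\medskip\noindent\emph{Step 2: {\rm(I)} for $\Psi=0$.}
The zero-field weight is now real and even. Hence $Q=Q_++z_yQ_+^\dagger$, where $Q_+$ collects the configurations with $P_y=+$. By Step~1, $Q_+$ has no zeros in the open unit polydisc. So (R2) gives (I).

\medskip\noindent\emph{Step 3: {\rm(I)} in general.}
We switch on the non-zero terms $\Psi_A+\eta_AP_{a(A)}$ with $A\subset V$, one at a time. Suppose that (I) holds before the term $A$ is added, and write $a=a(A)$. Let $Z_V$ denote that earlier partition function, with $h_a$ increased by $\eta_A$. The new partition function is $Z_V+Z_V[e^{\Psi_A}-1]$. Since $\eta_A\le1/24$, \eqref{one} gives
\[
|Z_V|\ge\eta_A\,|Z_V[P_a=+]|>0 .
\]
On the other hand, \eqref{dom} and \eqref{pin} with $y=a$ and $B=A$ give
\[
|Z_V[e^{\Psi_A}-1]|\le2\|\Psi_A\|_\infty\,2^{|A|}\,2C^{|A|-1}\,|Z_V[P_a=+]|
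=\frac4C\,\eta_A\,|Z_V[P_a=+]| .
\]
As $C>4$, the new partition function does not vanish.

\medskip\noindent\emph{Step 4: {\rm(II)}.}
Let $B\ne\emptyset$ be anchored, and choose $y\in B$ with $\re h_y\ge J_0$. Each component of $B\setminus\{y\}$ is a component of $B$ or contains a neighbour of $y$. So $B\setminus\{y\}$ is anchored for $h'$. By \eqref{pin} and \eqref{one},
\[
|Z_V[P_B=+]|\le\frac{2C^{|B|-1}}{1-e^{-2J_0}}\,|Z_V|\le C^{|B|}|Z_V| .
\]
This completes the induction.
\end{proof}

\end{document}
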